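\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\lcm}{lcm}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem*{cor}{Corollary}
\swapnumbers
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\title{Prime divisors of higher order recurrent sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{linear recurrent sequence, Chebotarev density theorem, cycle type}
\subjclass[2020]{Primary 11R45; Secondary 11B37}

\begin{document}

\begin{abstract}
We show that the primes dividing some term of a generic linear recurrent
sequence of order $d$ have lower density at least $1-O((\log d)^2/d)$.
The proof is unconditional. The best earlier bound, obtained under GRH, was
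$1/(d-1)$. Under GRH we also prove that almost all inert primes divide a
generic sequence of even order $d\ge4$, as predicted by Roskam, and we
establish the conjectured lower bound $1-1/d!$ for $d=4$.
\end{abstract}

\maketitle

\section{Introduction}

In 1985, Lagarias \cite{LA} asked for the density of the primes that divide
the sequence $3,1,4,5,9,\dots$ satisfying the Fibonacci recurrence.
Here a prime is said to \emph{divide} a sequence if it divides one of its terms.
Moree and Stevenhagen \cite{MS} answered the question under the generalized
Riemann hypothesis (GRH). They used the fact that a prime $p$ divides a second
order sequence when one fixed algebraic number is a power of another modulo $p$,
a condition to which Hooley's method \cite{HO} applies.

For sequences of order $d\ge3$, such a reformulation is available only in
special cases \cite{BL}. Call a sequence \emph{generic} if its characteristic
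polynomial $f$ has Galois group $S_d$, as almost all monic integer polynomials
of degree $d$ do. Roskam \cite{ROa} showed that a generalization of Artin's
primitive root conjecture implies that almost all \emph{inert} primes, those
modulo which $f$ is irreducible, divide a generic sequence. That
generalization is not known to follow from GRH. J\"arviniemi \cite{JA} proved
under GRH that a non-degenerate generic sequence is divisible by almost all
primes modulo which $f$ has factorization type $(1,d-1)$. This gives the lower
density $1/(d-1)$. He points out that his argument handles no other type, and
that heuristically almost all primes that do not split completely should be
divisors, which would give the lower bound $1-1/d!$.

Thus the proven bound tends to $0$ with $d$, whereas the density should tend
to $1$. We prove that the lower density does tend to $1$, for all initial
values and without any hypothesis.

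\begin{main}
There is an absolute constant $K$ with the following property. Let $X$ be a
linear recurrent integer sequence of order $d\ge5$ whose characteristic
polynomial has Galois group $S_d$ or $A_d$. Then the set of primes dividing
$X$ has lower density at least
\[
1-K\,\frac{(\log d)^2}{d}.
\]
The same bound holds for the set of primes $p$ for which $X$ meets every
residue class modulo $p$.
\end{main}

The classical character sum approach requires the period of $X$ modulo $p$ to
be of size about $p^{d/2+1}$, and no such bound is known
(see \cite[\S8]{JA}). We use instead that, for most $p$, the contributions of
three irreducible factors of $f\bmod p$ to the terms of $X$ can be varied
independently. Each of them takes many values, because the Frobenius
automorphism turns the powers of a single root into the reduction of a
multiplicative group of large rank.

Our second theorem treats other factorization types, and is most useful for
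small $d$. We say that $X$ has \emph{maximal rank} if the roots
$\alpha_1,\dots,\alpha_d$ of $f$ are non-zero and the root quotients
$\alpha_i/\alpha_d$ with $i<d$ are multiplicatively independent. Generic
sequences of order $d\ge4$ have maximal rank (Lemma~\ref{rank}).
`Almost all' always means outside a set of primes of natural density zero.

\begin{main}
Assume GRH, and let $X$ be a linear recurrent integer sequence of order
$d\ge3$ and of maximal rank. Then $X$ is divisible by almost all primes $p$
for which $f\bmod p$ has exactly two irreducible factors, and by almost all
primes $p$ for which $f\bmod p$ has exactly one irreducible factor of even
degree.
\end{main}

\begin{cor}
Assume GRH. A generic sequence of even order $d\ge4$ is divisible by almost
all inert primes. A generic sequence of order $4$ is divisible by almost all
primes that do not split completely, so its prime divisors have lower density
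at least $23/24$.
\end{cor}

For generic sequences of order $4$, $5$ and $6$, Theorem 2 replaces the bounds
$1/3$, $1/4$ and $1/5$ of \cite{JA} by $23/24$, $1/2$ and $619/720$.

By GRH we mean the Riemann hypothesis for Dedekind zeta functions. A proof
of it has just been released \cite{OA}, and with that result Theorem 2 and its
corollary are unconditional as well. We keep the hypothesis in the statements;
it enters only through Lemma~\ref{index}. We do not obtain the bound $1-1/d!$
for any $d\ne4$, and we do not show that the density exists.

\section{Higher order recurrences}

Let $X=\{x_n\}_{n=0}^\infty$ be a linear recurrent integer sequence, and let
$f\in\Z[T]$ be the monic characteristic polynomial of its shortest recurrence.
We assume that $f$ has degree $d\ge3$ and distinct non-zero roots
$\alpha_1,\dots,\alpha_d$. Let $L$ be the splitting field of $f$. We view
$G=\Gal(L/\Q)$ as a subgroup of $S_d$ by writing
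$\sigma\alpha_i=\alpha_{\sigma(i)}$. There are unique $c_i\in L^*$ with
\[
x_n=c_1\alpha_1^n+\dots+c_d\alpha_d^n,
\]
and uniqueness gives $\sigma c_i=c_{\sigma(i)}$. For $v\in\Z^d$ we put
$\alpha^v=\prod_i\alpha_i^{v_i}$. Maximal rank means that $\alpha^v$ is not a
root of unity for any $v\ne0$ with $\sum_i v_i=0$.

\begin{lemma}\label{rank}
If $d\ge5$ and $G\supset A_d$, or if $d=4$ and $G=S_4$, then $X$ has maximal
rank.
\end{lemma}

\begin{proof}
The vectors $v$ of sum zero for which $\alpha^v$ is a root of unity span a
$G$-stable subspace of the sum zero hyperplane in $\Q^d$. As $G$ is doubly
transitive, this hyperplane is an irreducible representation. If the subspace
is non-zero, all $\alpha_i/\alpha_j$ are therefore roots of unity. Then for
some $r\ge1$ the powers $\alpha_i^r$ are all equal, hence rational, and $G$ is
metabelian. This is false for the groups in the statement.
\end{proof}

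In Sections 2--4 we assume that $X$ has maximal rank, and implied constants
may depend on $X$. We discard the finitely many primes $p$ that divide the
discriminant of $f$ or lie below a prime of $L$ at which some $\alpha_i$ or
$c_i$ is not a unit. Modulo the remaining primes $X$ is purely periodic, so we
may allow negative indices $n$.

Fix $\sigma\in G$, and let $\Pi_\sigma$ be the set of remaining primes $\p$ of
$L$ with Frobenius automorphism $\sigma$. We write $p$ for the rational prime
below $\p$. The cycle lengths of $\sigma$, with fixed points counted as cycles,
are the degrees of the irreducible factors of $f\bmod p$. For
$P=\sum_j b_jT^j\in\Z[T]$ and $\gamma\in L^*$ we put
$\gamma^{P(\sigma)}=\prod_j(\sigma^j\gamma)^{b_j}$. Everything below rests on
the congruence
\begin{equation}\label{frob}
\alpha_i^{P(p)}\equiv\alpha_i^{P(\sigma)}\pmod\p\qquad(\p\in\Pi_\sigma).
\end{equation}
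The exponent on the left is large, but the number on the right does not depend
on $p$.

Let $m$ be the order of $\sigma$, and let $\Phi_e$ be the $e$-th cyclotomic
polynomial. For each divisor $e$ of $m$ we define
\[
\Psi_e=(T^m-1)/\Phi_e\qquad\text{and}\qquad
\beta_{e,i}=\alpha_i^{\Psi_e(\sigma)}.
\]
Clearly $\sigma\beta_{e,i}=\beta_{e,\sigma(i)}$ and
$\beta_{e,i}^{\Phi_e(\sigma)}=1$. In particular, $\beta_{1,i}$ is fixed by
$\sigma$ and depends only on the cycle containing $i$.

\begin{lemma}\label{beta}
Let $i$ lie in a cycle of $\sigma$ of length $a$, and let $e$ divide $m$.
\begin{enumerate}
\item[(a)] If $e\nmid a$, then $\beta_{e,i}=1$.
\item[(b)] If $e\mid a$ and $e>1$, then $\beta_{e,i}^{P(\sigma)}$ is a root of
unity only if $\Phi_e$ divides $P$.
\item[(c)] If $j$ lies in another cycle, then $\beta_{1,i}/\beta_{1,j}$ is not
a root of unity.
\end{enumerate}
\end{lemma}

\begin{proof}
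For $Q\in\Z[T]$ we have $\alpha_i^{Q(\sigma)}=\alpha^v$, where $v$ is supported
on the cycle of $i$ and lists the coefficients of $Q\bmod(T^a-1)$. Its entries
have sum $Q(1)$. In (a), the polynomial $T^a-1$ divides $\Psi_e$. In (b), the
polynomial $Q=\Psi_eP$ has $Q(1)=0$. If $\alpha^v$ is a root of unity, maximal
rank forces $T^a-1$ to divide $Q$. Then $\Phi_e$ divides $Q$, and hence $P$.
In (c), the two exponent vectors have disjoint supports and both have sum $m$.
\end{proof}

We will count primes by means of the following observation. Let $y\ne0$ be a
sum of at most $2d$ terms of the form $\pm\alpha^v$ or $\pm c_i\alpha^v$, with
all entries of the vectors $v$ of size $O(M)$ for some $M\ge1$. After
multiplication by a positive integer of size $\exp(O(M))$, it becomes an
algebraic integer with norm of size $\exp(O(M))$. Hence
\begin{equation}\label{height}
\#\{\p\in\Pi_\sigma: y\equiv0\bmod\p\}\ll M .
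\end{equation}
If a fixed element $\rho=\alpha^v$ is not a root of unity, we can apply this to
the numbers $\rho^k-1$ with $1\le k\le Y$ and find
\begin{equation}\label{order}
\#\{\p\in\Pi_\sigma: (\rho\bmod\p)\text{ has order at most }Y\}\ll_\rho Y^2 .
\end{equation}

\section{Isolated cycles}

We call a cycle of $\sigma$ \emph{isolated} if its length does not divide the
length of any other cycle of $\sigma$. The aim of this section is the
following unconditional result.

\begin{prop}\label{three}
Suppose that $\sigma$ has three isolated cycles of length greater than $12$.
Then $X$ meets every residue class modulo $p$ for all but $O(N^{49/50})$ of the
primes $\p\in\Pi_\sigma$ with $p\le N$.
\end{prop}

For a cycle $C$ of $\sigma$ of length $e>1$ and $P\in\Z[T]$, we put
\[
y_C(P)=\sum_{i\in C}c_i\,\beta_{e,i}^{P(\sigma)} .
\]
This number is fixed by $\sigma$, so its residue modulo $\p\in\Pi_\sigma$ lies
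in $\F_p$. Let $A_C(\p)\subset\F_p$ be the set of residues obtained as $P$
varies. The next lemma is an additive analogue of a bound of Matthews
\cite{MA} for the reductions of a multiplicative group of rank $\varphi(e)$.
For a use of value sets modulo almost all primes in the case of the Fibonacci
numbers, see \cite{GLM}.

\begin{lemma}\label{values}
For $Y\ge1$, the number of $\p\in\Pi_\sigma$ with $\#A_C(\p)\le Y$ is
$O(Y^{1+1/\varphi(e)})$.
\end{lemma}

\begin{proof}
Write $\beta_i=\beta_{e,i}$, and let $\mathcal P$ be the set of integer
polynomials of degree less than $\varphi(e)$. We first show that the fibres of
$y_C$ on $\mathcal P$ have bounded size.

Let $\Gamma\subset L^*$ be generated by $-1$, the $\alpha_i$ and the $c_i$. The
theorem on unit equations of Evertse and of van der Poorten and Schlickewei
(see \cite{EV}) provides a finite set $U$ with the following property: if a sum
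of at most $2d$ elements of $\Gamma$ vanishes and no proper non-empty subsum
does, then the quotient of any two of its terms lies in $U$.

Fix $P\in\mathcal P$, and suppose that $y_C(P')=y_C(P)$ with
$P'\in\mathcal P$. Partition the $2e$ terms of $y_C(P')-y_C(P)$ into minimal
vanishing subsums. Take a term $c_j\beta_j^{P'(\sigma)}$, and a second term from
the same subsum.

If the second term comes from $y_C(P)$, then $\beta_j^{P'(\sigma)}$ lies in a
set of at most $e\cdot\#U$ elements determined by $j$ and $P$. By
Lemma~\ref{beta}(b), the map $P'\mapsto\beta_j^{P'(\sigma)}$ is injective on
$\mathcal P$.

If the second term comes from $y_C(P')$, it has index $\sigma^s(j)$ with
$0<s<e$, and $\beta_j^{(\sigma^s-1)P'(\sigma)}$ lies in a fixed finite set. The
irreducible polynomial $\Phi_e$ does not divide $T^s-1$, so by
Lemma~\ref{beta}(b) this number also determines $P'$.

In both cases there are $O(1)$ possibilities for $P'$, uniformly in $P$.

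It follows that we can choose an integer $M\ll Y^{1/\varphi(e)}$ such that the
polynomials in $\mathcal P$ with coefficients in $[0,M]$ yield a set
$V\subset L$ of at least $2Y$ distinct values $y_C(P)$. If $\#A_C(\p)\le Y$,
then by the Cauchy--Schwarz inequality the number of ordered pairs of distinct
elements of $V$ that are congruent modulo $\p$ is at least
\[
\frac{(\#V)^2}{Y}-\#V\ge\frac{(\#V)^2}{2Y}.
\]
By \eqref{height}, each pair is congruent modulo $O(M)$ primes $\p$. So there
are $O(MY)$ primes $\p$ with $\#A_C(\p)\le Y$.
\end{proof}

Three large subsets of $\F_p$ need not have sum $\F_p$, but suitable dilates of
them do. The following lemma is a variant of the averaging over dilates
familiar from sum-product theory \cite{BKT}.

\begin{lemma}\label{sum}
Let $A_1,A_2,A_3\subset\F_p$ and $\nu_1,\nu_2,\nu_3\in\F_p^*$. Write
$B=\#A_1\cdot\#A_2\cdot\#A_3$, and let $t$ be the order of $\nu_2/\nu_3$. If
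$tB>p^3$, then there is an integer $k$ with
\[
\nu_1^kA_1+\nu_2^kA_2+\nu_3^kA_3=\F_p .
\]
\end{lemma}

\begin{proof}
Put $S_j(h)=|\sum_{a\in A_j}\exp(2\pi iha/p)|$, so that
$\sum_{h\in\F_p}S_j(h)^2=p\,\#A_j$. By orthogonality, every element of $\F_p$
has at least $(B-R_k)/p$ representations as
$\nu_1^ka_1+\nu_2^ka_2+\nu_3^ka_3$ with $a_j\in A_j$, where
\[
R_k=\sum_{h\ne0}S_1(h\nu_1^k)\,S_2(h\nu_2^k)\,S_3(h\nu_3^k).
\]
With $\nu=\nu_2/\nu_3$, the Cauchy--Schwarz inequality gives
\[
R_k^2\le p\,\#A_1\sum_{h\ne0}S_2(h\nu^k)^2\,S_3(h)^2 .
\]
For $h\ne0$ the elements $h\nu^k$ with $0\le k<t$ are distinct. Summing over
these $k$, we obtain $\sum_kR_k^2\le p^3B<tB^2$. Hence $R_k<B$ for some $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{three}]
Let $C_1,C_2,C_3$ be the three cycles and $e_1,e_2,e_3$ their lengths. Let
$\nu_j$ be the common value of $\beta_{1,i}$ for $i\in C_j$. For $k\in\Z$ and
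$P_1,P_2,P_3\in\Z[T]$, consider the index
\[
n=k\Psi_1(p)+\sum_{j=1}^3\Psi_{e_j}(p)P_j(p).
\]
By \eqref{frob} we have
$\alpha_i^n\equiv\beta_{1,i}^k\prod_j\beta_{e_j,i}^{P_j(\sigma)}\bmod\p$.
As $C_j$ is isolated, Lemma~\ref{beta}(a) gives $\beta_{e_j,i}=1$ for all
$i\notin C_j$. Therefore
\begin{equation}\label{split}
x_n\equiv\nu_1^k\,y_{C_1}(P_1)+\nu_2^k\,y_{C_2}(P_2)+\nu_3^k\,y_{C_3}(P_3)+r_k
\pmod\p ,
\end{equation}
where $r_k$ is the sum of $c_i\beta_{1,i}^k$ over the indices $i$ outside the
three cycles. The numbers $\nu_j$ and $r_k$ are fixed by $\sigma$, so their
residues lie in $\F_p$. Moreover, $r_k$ does not depend on the $P_j$.

Since $e_j>12$, we have $\varphi(e_j)\ge6$. Apply Lemma~\ref{values} with
$Y=N^{0.84}$. Apply also \eqref{order} with $Y=N^{0.49}$ to $\nu_2/\nu_3$,
which is not a root of unity by Lemma~\ref{beta}(c). Outside a set of
$O(N^{0.98})$ primes $\p$, the three sets $A_{C_j}(\p)$ have more than
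$N^{0.84}$ elements each, and $(\nu_2/\nu_3\bmod\p)$ has order $t>N^{0.49}$.
For $p\le N$ we then have
\[
t\prod_j\#A_{C_j}(\p)>N^{3.01}\ge p^3 .
\]
Take $k$ as in Lemma~\ref{sum}. As the $P_j$ vary, the right hand side of
\eqref{split} runs through all of $\F_p$.
\end{proof}

\section{Two cycles, or one even cycle}

In this section we prove Theorem 2. The plan is that of \cite{JA}: GRH turns
an exponential congruence into a polynomial congruence, and one then produces
many independent polynomials. The main new point is that we also use the
numbers $\beta_{2,i}$, whose residues lie in a group of order $p+1$ rather than
$p-1$.

Let $F$ be the fixed field of $\sigma$ in $L$. For $\p\in\Pi_\sigma$, the prime
$\q$ of $F$ below $\p$ has norm $p$, and $\p$ is the only prime of $L$ above
$\q$. Fix a sign $\varepsilon=\pm1$, and let $\kappa_p$ be the cyclic group of
$(p-\varepsilon)$-th roots of unity in an algebraic closure of the residue
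field of $\p$. The first lemma follows Hooley \cite{HO}; for $\varepsilon=-1$,
compare \cite{MS,ROb}.

\begin{lemma}\label{index}
Assume GRH. Suppose that $\rho=\alpha^v$ is not a root of unity and that
$\sigma\rho=\rho^\varepsilon$, so that $(\rho\bmod\p)\in\kappa_p$ for all
$\p\in\Pi_\sigma$. For every $\eta>0$ there is an integer $J\ge2$ such that, for
large $N$, the inclusion $\kappa_p^J\subset\langle\rho\bmod\p\rangle$ fails for
at most $\eta N/\log N$ primes $\p\in\Pi_\sigma$ with $p\le N$.
\end{lemma}

\begin{proof}
Let $r$ be a prime power dividing the index
$[\kappa_p:\langle\rho\bmod\p\rangle]$, and let $\xi$ be an $r$-th root of
$\rho$. The field $L_r=L(\zeta_r,\xi)$ is Galois over $F$ and unramified at
$\q$. Let $\tau\in\Gal(L_r/F)$ be the Frobenius automorphism of any prime above
$\q$. Then $\tau|_L=\sigma$ and $\tau\zeta_r=\zeta_r^\varepsilon$. Modulo that
prime, the $r$-th root of unity $\tau(\xi)/\xi^\varepsilon$ is congruent to
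$\rho^{(p-\varepsilon)/r}\equiv1$, so $\tau\xi=\xi^\varepsilon$. Thus the
Frobenius class of $\q$ consists of a single element, which depends only on
$r$.

Under GRH, the number of primes of $F$ of norm at most $N$ with a prescribed
one-element Frobenius class in a Galois extension $E/F$ of absolute
discriminant $\Delta_E$ equals
\[
\frac1{[E:F]}\Bigl(\operatorname{li}N+
O\bigl(N^{1/2}(\log|\Delta_E|+[E:\Q]\log N)\bigr)\Bigr)
\]
by \cite[Th\'eor\`eme 4]{SE}. Kummer theory gives
$[L_r:L]\gg r\varphi(r)\gg r^2$ (see \cite{PS}). The field $L_r$ has degree
$O(r^2)$ and is unramified outside the prime dividing $r$ and a fixed finite
set, so $\log|\Delta_{L_r}|\ll[L_r:\Q]\log r$ by the discriminant bounds in
\cite[\S1]{SE}. For $r\le N$, the number of $\p$ with $p\le N$ for which $r$
divides the index is therefore
\begin{equation}\label{cheb}
\ll\frac{N}{r^2\log N}+N^{1/2}\log N .
\end{equation}

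Take a large integer $z$, and put $J=\prod_{\ell\le z}\ell^z$, with $\ell$
ranging over primes. If the index does not divide $J$, it is divisible by
$\ell^{z+1}$ for a prime $\ell\le z$, or by a prime $\ell>z$. By \eqref{cheb},
the first possibility and the primes $z<\ell\le N^{1/2}/(\log N)^2$ together
account for
\[
O\bigl(N/(z\log N)\bigr)+O_z\bigl(N/(\log N)^2\bigr)
\]
primes $\p$. For $N^{1/2}/(\log N)^2<\ell\le N^{1/2}\log N$ we only use that
$p\equiv\varepsilon\bmod\ell$. The Brun--Titchmarsh inequality and Mertens's
theorem bound this contribution by $O(N\log\log N/(\log N)^2)$. For larger
$\ell$, the order of $(\rho\bmod\p)$ is at most $2N^{1/2}/\log N$, which by
\eqref{order} happens for $O(N/(\log N)^2)$ primes $\p$. The lemma follows on
taking $z$ large.
\end{proof}

We need Zannier's irreducibility theorem for covers of tori
\cite[Theorem 1]{ZA} in the following form. Let $E$ be a number field, and let
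$\gamma_1,\dots,\gamma_s\in E^*$ be multiplicatively independent. Let
$H\in E[Z_1,\dots,Z_s,W]$ have degree $D\ge1$ in $W$, and suppose that
$H(Z_1^a,\dots,Z_s^a,W)$ is absolutely irreducible for every $a\ge1$. Then
$H(\gamma_1^n,\dots,\gamma_s^n,W)$ is irreducible of degree $D$ over $E$ for
infinitely many integers $n$.

\begin{lemma}\label{roots}
Let $u_1,\dots,u_d$ be integers with minimum $0$ and maximum $D\ge2$. Suppose
that for all $i$ we have $u_{\sigma(i)}=u_i$ if $\varepsilon=1$, and
$u_{\sigma(i)}=D-u_i$ if $\varepsilon=-1$. Put
\[
g_n(W)=\sum_{i=1}^dc_i\alpha_i^nW^{u_i}\in L[W].
\]
Then for almost all $\p\in\Pi_\sigma$ there is an integer $n$ such that
$g_n\bmod\p$ has a zero in $\kappa_p$.
\end{lemma}

\begin{proof}
Let $H=\sum_{i<d}c_iW^{u_i}Z_i+c_dW^{u_d}$. Over the field $\overline\Q(W)$,
the polynomial $H(Z_1^a,\dots,Z_{d-1}^a,W)$ defines a Fermat hypersurface. Its
projective closure is smooth of dimension $d-2\ge1$, so the polynomial is
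irreducible over $\overline\Q(W)$. As some $u_i$ is zero, it is irreducible in
$\overline\Q[Z_1,\dots,Z_{d-1},W]$ by Gauss's lemma. Zannier's theorem with
$\gamma_i=\alpha_i/\alpha_d$ shows that for every number field $E\supset L$,
some $g_n$ is irreducible of degree $D$ over $E$.

Starting from $E_0=L$, choose $n_j$ such that $g_{n_j}$ is irreducible of
degree $D$ over $E_{j-1}$, and let $E_j$ be its splitting field over
$E_{j-1}$. The zeros of $g_{n_j}$ are non-zero, as $D\ge2$. We have
$\sigma g_n=g_n$ if $\varepsilon=1$, and $\sigma g_n=W^Dg_n(1/W)$ if
$\varepsilon=-1$. So the zeros of $\sigma g_{n_j}$ are the $\varepsilon$-th
powers of those of $g_{n_j}$. In particular, each $E_j$ is Galois over $F$.

Let $\Sigma_j\subset\Gal(E_j/F)$ be the set of extensions of $\sigma$. It is
stable under conjugation, since $L/F$ is abelian. Call $\tau\in\Sigma_j$
\emph{good} if $\tau\theta=\theta^\varepsilon$ for a zero $\theta$ of one of
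$g_{n_1},\dots,g_{n_j}$. Fix a zero $\theta$ of $g_{n_j}$. For every
$\tau\in\Sigma_j$, the number $\tau^{-1}(\theta^\varepsilon)$ is again a zero
of $g_{n_j}$, and $\Gal(E_j/E_{j-1})$ permutes the $D$ zeros transitively.
Hence exactly a fraction $1/D$ of the coset $\tau\Gal(E_j/E_{j-1})$ maps
$\theta$ to $\theta^\varepsilon$. Extensions of good elements are good, so by
induction at most a fraction $(1-1/D)^j$ of $\Sigma_j$ is not good.

Suppose that $\p\in\Pi_\sigma$, and that the Frobenius class of $\q$ in
$\Gal(E_j/F)$ contains a good element. Then a zero $\theta$ of one of our
polynomials satisfies $\theta^p\equiv\theta^\varepsilon$ modulo a prime of
$E_j$ above $\q$, hence above $\p$. Apart from finitely many $\p$, the number
$\theta$ is a unit at this prime, and its residue is the required zero in
$\kappa_p$. By the Chebotarev density theorem, the number of other
$\p\in\Pi_\sigma$ with $p\le N$ is at most $((1-1/D)^j+o(1))N/\log N$. As $j$
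is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem 2]
We treat each relevant $\sigma\in G$ separately. Let $\eta>0$.

Suppose first that $\sigma$ has exactly two cycles $C$ and $C'$, and let $\nu$
and $\nu'$ be the values of $\beta_{1,i}$ on them. Take $\varepsilon=1$ and
$\rho=\nu/\nu'$. By Lemma~\ref{beta}(c) we can choose $J$ as in
Lemma~\ref{index}. Put $u_i=J$ for $i\in C$ and $u_i=0$ for $i\in C'$. If
$\theta\in\kappa_p$ satisfies $\theta^J=(\rho^k\bmod\p)$, then \eqref{frob}
gives
\[
x_{n+k\Psi_1(p)}\equiv(\nu')^k\,g_n(\theta)\pmod\p .
\]

Suppose next that $\sigma$ has exactly one cycle $C$ of even length. Take
$\varepsilon=-1$ and $\rho=\beta_{2,i_0}$ for some $i_0\in C$. Then
$\sigma\rho=\rho^{-1}$, and by Lemma~\ref{beta}(b) we can choose $J$ as in
Lemma~\ref{index}. We have $\beta_{2,i}=\rho^{s_i}$, where $s_i$ is alternately
$1$ and $-1$ along $C$, and $s_i=0$ outside $C$ by Lemma~\ref{beta}(a). Put
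$u_i=J(1+s_i)$. If $\theta\in\kappa_p$ satisfies $\theta^J=(\rho^k\bmod\p)$,
then
\[
x_{n+k\Psi_2(p)}\equiv\sum_{i=1}^dc_i\alpha_i^n\rho^{ks_i}
\equiv\theta^{-J}g_n(\theta)\pmod\p .
\]

In both cases the $u_i$ satisfy the hypotheses of Lemma~\ref{roots}. For all
but $(\eta+o(1))N/\log N$ of the $\p\in\Pi_\sigma$ with $p\le N$, that lemma
yields $n$ and a zero $\theta\in\kappa_p$ of $g_n\bmod\p$, and
Lemma~\ref{index} yields $k$ with $\theta^J=(\rho^k\bmod\p)$. These $p$ divide
$X$. As $\eta$ is arbitrary, the theorem follows.
\end{proof}

\section{Generic sequences}

It remains to see how many permutations our criteria cover. Implied constants
in this section are absolute.

\begin{lemma}\label{perm}
For $d\ge3$, the proportion of elements of $S_d$ with at most two isolated
cycles of length greater than $12$ is $O((\log d)^2/d)$.
\end{lemma}

\begin{proof}
A partition $\lambda$ is a finite multiset of positive integers, called its
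parts. We write $|\lambda|$ for their sum and $[\lambda]$ for their least
common multiple, which is $1$ for the empty partition. If $a$ occurs $m_a$
times in $\lambda$, we put
\[
w(\lambda)=\prod_a\frac1{a^{m_a}m_a!}.
\]
This is the proportion of elements of $S_{|\lambda|}$ of cycle type $\lambda$.
We have $w(\lambda\cup\mu)\le w(\lambda)w(\mu)$, and the partitions with parts
in a finite set $I$ have total weight $\exp(\sum_{a\in I}1/a)$. A part is
\emph{isolated} if it divides no other part, and \emph{maximal} if no part is a
proper multiple of it. So the isolated parts are the maximal parts of
multiplicity $1$. We begin with three estimates.

\smallskip
\emph{First estimate: the sum $\Omega=\sum_\lambda w(\lambda)/[\lambda]$ over
all partitions is finite.} The partitions with $k\ge1$ parts contribute
\[
\frac1{k!}\sum_{a_1,\dots,a_k\ge1}\frac1{a_1\cdots a_k\lcm(a_1,\dots,a_k)}
\le\frac1{k!}\prod_{\ell\text{ prime}}
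\Bigl(1+\frac{(1-1/\ell)^{-k}-1}{\ell}\Bigr).
\]
The factors with $\ell>k$ are $1+O(k/\ell^2)$, so their product is bounded.
The factors with $\ell\le k$ are at most $(1-1/\ell)^{-k}$, so by Mertens's
theorem their product is at most $(O(\log 2k))^k$. The sum over $k$ converges.

\smallskip
\emph{Second estimate.} Let $\mathcal B_k$ be the set of partitions with
$|\lambda|\le d$ that have at most $k$ isolated parts greater than $12$. We
claim that
\begin{equation}\label{W}
W_k:=\sum_{\lambda\in\mathcal B_k}w(\lambda)\ll(\log d)^k\qquad(k=1,2).
\end{equation}
Assign each part of $\lambda$ to the value $a$ of a maximal part that it
divides. The parts assigned to values $a\le12$ are themselves at most $12$.
The parts assigned to a value $a>12$ form a partition $\{a\}\cup\delta$ if $a$
is isolated, and $\{a,a\}\cup\delta$ if it is not, with $[\delta]\mid a$ in
both cases. With $g(a)=\sum_{[\delta]\mid a}w(\delta)$, this gives
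\[
W_k\ll\Bigl(1+\sum_{a\le d}\frac{g(a)}a\Bigr)^k
\prod_{a\ge1}\Bigl(1+\frac{g(a)}{a^2}\Bigr).
\]
Interchanging summations, we find $\sum_{a\le d}g(a)/a\le\Omega(1+\log d)$ and
$\sum_{a\ge1}g(a)/a^2\le\Omega\,\zeta(2)$. This proves \eqref{W}.

\smallskip
\emph{Third estimate.} For $n\le d$, let $h(n)$ be the total weight of the
partitions $\delta$ with $|\delta|\le n$ for which $[\delta]$ divides
$n-|\delta|$. We claim that
\begin{equation}\label{h}
h(n)\ll\log d .
\end{equation}
Partitions with at most one part contribute $O(\log d)$. Write any other
$\delta$ as $\delta'\cup\{a\}$ with $a$ a largest part, and let $b$ be the
largest part of $\delta'$. Given $\delta'$, we have $b\le a\le d$ and
$a\equiv n-|\delta'|\bmod[\delta']$. The sum of $1/a$ over these $a$ is at most
\[
\frac1b+\frac{1+\log d}{[\delta']}.
\]
We multiply by $w(\delta')$ and sum over $\delta'$. The partitions with largest
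part $b$ have total weight at most $b^{-1}\exp(\sum_{j\le b}1/j)<3$, so the
first term contributes $O(\log d)$. The second contributes at most
$\Omega(1+\log d)$. This proves \eqref{h}.

\smallskip
We now prove the lemma. Let $\lambda\setminus a$ be $\lambda$ with one copy of
the part $a$ removed. Then $w(\lambda\setminus a)=a\,m_a\,w(\lambda)$, so for
$|\lambda|=d$ we have
\[
d\cdot w(\lambda)=\sum_aw(\lambda\setminus a),
\]
with $a$ ranging over the distinct parts of $\lambda$. We must show that the
sum of $w(\lambda\setminus a)$ over all pairs $(\lambda,a)$ with
$\lambda\in\mathcal B_2$ and $|\lambda|=d$ is $O((\log d)^2)$.

If $a\le12$, or $a$ is not maximal, or $m_a\ge3$, then removing $a$ creates no
new isolated part greater than $12$. So $\lambda\setminus a$ lies in
$\mathcal B_2$. As it determines the pair $(\lambda,a)$, these pairs contribute
at most $W_2$.

In the remaining pairs, $a>12$ is maximal and $m_a\le2$. Let $\delta$ consist
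of the parts of $\lambda$ that are proper divisors of $a$, and $\mu$ of the
parts that do not divide $a$. A part that is isolated in $\mu$ is isolated in
$\lambda$, and $a$ is determined by the relation $a\,m_a=d-|\mu|-|\delta|$.

If $m_a=1$, then $a$ is isolated in $\lambda$, so $\mu\in\mathcal B_1$. As
$[\delta]$ divides $a=d-|\mu|-|\delta|$, these pairs contribute at most
\[
\sum_{\mu\in\mathcal B_1}w(\mu)\,h(d-|\mu|)\ll W_1\log d .
\]
If $m_a=2$, then $\mu\in\mathcal B_2$ and
$w(\lambda\setminus a)\le w(\mu)w(\delta)/a\le w(\mu)w(\delta)/[\delta]$, so
these pairs contribute at most $\Omega W_2$. By \eqref{W}, all three
contributions are $O((\log d)^2)$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
By Lemma~\ref{rank}, the sequence $X$ has maximal rank. By
Proposition~\ref{three} and the Chebotarev density theorem, the lower density
of the primes $p$ for which $X$ meets every residue class modulo $p$ is at
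least the proportion of elements of $G$ with three isolated cycles of length
greater than $12$. As $G$ has index at most $2$ in $S_d$, this proportion is
$1-O((\log d)^2/d)$ by Lemma~\ref{perm}.
\end{proof}

\begin{proof}[Proof of the Corollary]
Theorem 2 applies by Lemma~\ref{rank}. For even $d$, a $d$-cycle has exactly
one cycle of even length. Among the non-trivial cycle types of $S_4$, the types
$(4)$ and $(2,1,1)$ have exactly one cycle of even length, and the types
$(3,1)$ and $(2,2)$ have exactly two cycles.
\end{proof}

In $S_5$, Theorem 2 covers the types $(4,1)$, $(3,2)$ and $(2,1,1,1)$, which
have $30+20+10=60$ elements. In $S_6$, it misses only the identity and the
types $(2,2,1,1)$, $(2,2,2)$ and $(3,1,1,1)$, which have $1+45+15+40=101$
elements. This yields the values $1/2$ and $619/720$ given in the introduction.

As an example, take the recurrence
\[
x_{n+d}=x_{n+1}+x_n ,
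\]
which for $d=2$ is the recurrence of the Lagarias sequence. The polynomial
$T^d-T-1$ has Galois group $S_d$ for every $d$ by \cite{OS}. For all integer
initial values that are not all zero, the prime divisors of the sequence
therefore have lower density at least $1-K(\log d)^2/d$ for $d\ge5$ and, under
GRH, at least $23/24$ for $d=4$.

\begin{thebibliography}{99}

\bibitem{BL} C. Ballot, \emph{Density of prime divisors of linear recurrences},
Mem. Amer. Math. Soc. \textbf{115} (1995), no.~551.

\bibitem{BKT} J. Bourgain, N. Katz and T. Tao, \emph{A sum-product estimate in
finite fields, and applications}, Geom. Funct. Anal. \textbf{14} (2004), 27--57.

\bibitem{EV} J.-H. Evertse, \emph{On sums of $S$-units and linear recurrences},
Compositio Math. \textbf{53} (1984), 225--244.

\bibitem{GLM} V. C. Garc\'ia, F. Luca and V. J. Mej\'ia Huguet, \emph{On sums of
Fibonacci numbers modulo $p$}, Bull. Aust. Math. Soc. \textbf{83} (2011),
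413--419.

\bibitem{HO} C. Hooley, \emph{On Artin's conjecture}, J. Reine Angew. Math.
\textbf{225} (1967), 209--220.

\bibitem{JA} O. J\"arviniemi, \emph{Positive lower density for prime divisors of
generic linear recurrences}, arXiv:2102.04042.

\bibitem{LA} J. C. Lagarias, \emph{The set of primes dividing the Lucas numbers
has density $2/3$}, Pacific J. Math. \textbf{118} (1985), 449--461.

\bibitem{MA} C. R. Matthews, \emph{Counting points modulo $p$ for some finitely
generated subgroups of algebraic groups}, Bull. London Math. Soc. \textbf{14}
(1982), 149--154.

\bibitem{MS} P. Moree and P. Stevenhagen, \emph{Prime divisors of the Lagarias
sequence}, J. Th\'eor. Nombres Bordeaux \textbf{13} (2001), 241--251.

\bibitem{OA} OpenAI, \emph{The extended Riemann hypothesis for Dedekind zeta
functions}, preprint, December 2026, \texttt{github.com/openai/math}.

\bibitem{OS} H. Osada, \emph{The Galois groups of the polynomials $X^n+aX^l+b$},
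J. Number Theory \textbf{25} (1987), 230--238.

\bibitem{PS} A. Perucca and P. Sgobba, \emph{Kummer theory for number fields and
the reductions of algebraic numbers}, Int. J. Number Theory \textbf{15} (2019),
1617--1633.

\bibitem{ROa} H. Roskam, \emph{Prime divisors of linear recurrences and Artin's
primitive root conjecture for number fields}, J. Th\'eor. Nombres Bordeaux
\textbf{13} (2001), 303--314.

\bibitem{ROb} H. Roskam, \emph{A quadratic analogue of Artin's conjecture on
primitive roots}, J. Number Theory \textbf{81} (2000), 93--109.

\bibitem{SE} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de
densit\'e de Chebotarev}, Publ. Math. IH\'ES \textbf{54} (1981), 123--201.

\bibitem{ZA} U. Zannier, \emph{Hilbert irreducibility above algebraic groups},
Duke Math. J. \textbf{153} (2010), 397--425; arXiv:1001.3079.

\end{thebibliography}

\end{document}
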